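\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\jv}{\mathbf{j}}
\newcommand{\es}{\mathbf{e}_s}
\newcommand{\nA}{\nabla_{\!\A}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\dd}{\partial}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\theo}{\Theta_0}
\newcommand{\fone}{\mathcal{E}^{\mathrm{1D}}}
\newcommand{\eone}{E^{\mathrm{1D}}}
\newcommand{\Hc}{H_{\mathrm{c}}}
\newcommand{\Hcc}{H_{\mathrm{c}2}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

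\begin{document}

\title{Surface Superconductivity in Type-I Superconductors:\\ One-Dimensional Symmetry and the\\ Saint-James--de Gennes Phase Diagram}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the 2D Ginzburg-Landau functional, with self-consistent magnetic field, for a macroscopic sample and a fixed value of the parameter $\kappa$. In 1963 Saint-James and de Gennes predicted that a superconducting sheath survives above the bulk critical field if and only if $\kappa>\theo/\sqrt2\approx0.417$, a range which includes type-I materials. We prove this for global minimizers and determine the sheath. For every $\kappa>0$ and every field above the bulk critical one, the ground state in a half-plane is unique up to gauge and depends only on the distance to the boundary. In large smooth domains this gives the energy to second order and the uniform convergence of the density and of the induced field. In the type-I case the known energy decoupling has the wrong sign. We replace it by a calibration that is nonlinear in the density, built from a monotonicity property of the 1D equations.
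\end{abstract}

\tableofcontents

\section{Introduction}

In Ginzburg-Landau (GL) theory, a long cylindrical superconductor in an axial magnetic field of strength $H$ has the free energy
\begin{equation}\label{eq:GL}
\int\Big\{|(\nabla-i\kappa H\A)\Psi|^2-\kappa^2|\Psi|^2+\tfrac12\kappa^2|\Psi|^4+(\kappa H)^2|\curl\A-1|^2\Big\},
\end{equation}
where the integral runs over the cross-section; see~\cite{FH2,SS}. The material is of type I if $\kappa<1/\sqrt2$ and of type II if $\kappa>1/\sqrt2$. The bulk of a large sample becomes normal at the thermodynamic field $\Hc=1/\sqrt2$ in the first case, and at $\Hcc=\kappa$ in the second.

Saint-James and de Gennes~\cite{SJdG} found that near a boundary the normal state is linearly unstable up to the field $\Hcc/\theo$, where
\begin{equation}\label{eq:theta}
\theo:=\inf_{\tau\in\R}\ \inf_{\|f\|_{L^2(\R^+)}=1}\int_0^\infty\diff t\,\big\{f'^2+(t-\tau)^2f^2\big\}\approx0.59 .
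\end{equation}
Comparing the three fields leads to the following classification.
\begin{itemize}
\item If $\kappa\le\theo/\sqrt2$, the whole sample is normal above $\Hc$.
\item If $\theo/\sqrt2<\kappa<1/\sqrt2$, the material is of type I but has a superconducting sheath for $\Hc<H<\Hcc/\theo$.
\item If $\kappa\ge1/\sqrt2$, there is a sheath for $\Hcc<H<\Hcc/\theo$.
\end{itemize}
The sheath is usually computed from the 1D GL equations~\cite{FK}.

This picture rests on two assumptions. One is that no sheath of finite amplitude beats the normal state while the latter is linearly stable. There is little room here: the bifurcation from the normal state is found numerically to turn subcritical when $\kappa$ is only a few percent below $\theo/\sqrt2$, see~\cite{Fe,CS}. The other assumption is that the sheath is one-dimensional, so that it neither breaks into droplets nor contains vortices.

The rigorous theory has mostly dealt with the limit $\kappa\to\infty$, in which the induced field can be replaced by the applied one:
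\begin{itemize}
\item \cite{LP,HP,FH1} determine the third critical field;
\item \cite{Pan} shows that the energy is evenly spread along the boundary, and conjectures that $|\Psi|$ converges there to a constant;
\item \cite{AH,FHP} identify the surface energy with a 1D energy in part of the surface regime, and Correggi and Rougerie~\cite{CR1} do so in all of it;
\item \cite{CR2}, which is our starting point, expands the energy to second order and proves Pan's conjecture in smooth domains. The curvature term is made explicit in~\cite{CR3}.
\end{itemize}
For fixed $\kappa$, concentration at the boundary of large type-II samples is proved in~\cite{Alm}, 1D models are studied in~\cite{BH}, and~\cite{AD} contains numerical evidence for the threshold $\theo/\sqrt2$. We know of no proof of either assumption for type-I materials. In this paper we prove both.

It is convenient to set
\[
\lambda:=\Hcc/H,\qquad\gamma:=\Hcc/\Hc=\sqrt2\,\kappa,\qquad\psi:=\sqrt\lambda\,\Psi ,
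\]
and to measure lengths in units of $(\kappa H)^{-1/2}$. Up to a factor $\lambda$, the energy density in~\eqref{eq:GL} becomes
\begin{equation}\label{eq:e}
e(\psi,\A):=|\nA\psi|^2-\lambda|\psi|^2+\tfrac12|\psi|^4+\tfrac12\gamma^2(B-1)^2,\qquad\nA:=\nabla-i\A,\quad B:=\curl\A .
\end{equation}
The cross-section is $\Omega_\eps:=\eps^{-1}\Omega$, with $\Omega\subset\R^2$ smooth, bounded and simply connected. We denote by $E_\eps$ the minimum of $\int_{\Omega_\eps}e$ over $H^1(\Omega_\eps;\mathbb C)\times H^1(\Omega_\eps;\R^2)$, and let $\eps\to0$ with $\lambda$ and $\gamma$ fixed. The condition $H>\max\{\Hc,\Hcc\}$ reads
\begin{equation}\label{eq:regime}
0<\lambda<\min\{1,\gamma\}.
\end{equation}
On the half-plane $\R^2_+=\{(s,t):t>0\}$, the pair $\psi=f(t)$, $\A=-a(t)\es$ has the energy per unit length
\begin{equation}\label{eq:1D}
\fone[f,a]:=\int_0^\infty\diff t\,\Big\{f'^2+a^2f^2-\lambda f^2+\tfrac12f^4+\tfrac12\gamma^2(a'-1)^2\Big\}.
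\end{equation}
Let $\eone$ be the infimum over real $f,a$ with $f,f',af,a'-1\in L^2(\R^+)$. We show that under~\eqref{eq:regime} this problem describes all 2D minimizers, and that in the limit $\eps\to0$ superconductivity disappears at the field
\begin{equation}
\boxed{H_{\mathrm c3}=\max\big\{\Hc,\ \Hcc/\theo\big\}\qquad\text{for every }\kappa>0.}
\end{equation}
The precise statements are in Section~\ref{sec:results}. Routine facts about~\eqref{eq:1D} are proved in Appendix~\ref{sec:app}.

\medskip
\noindent\textbf{Notation.} The positive constants $c,C$ may depend on $\lambda,\gamma,\Omega$ but not on $\eps$. We write $n=|\psi|^2$, $\jv=\mathrm{Im}(\bar\psi\nA\psi)$ and $\nabla^\perp=(-\dd_t,\dd_s)$. A prime is a derivative in $t$. For a one-parameter family of functions of $t$, a dot is the derivative in the parameter at fixed~$t$.

We use the following standard facts from~\cite{FH2,SS}. One has $1/2<\theo<1$, and~\eqref{eq:theta} is attained at $\tau=\sqrt{\theo}$ by a positive function with $f'(0)=0$. For $B=1$, the bottom of the spectrum of $-\nA^2$ is $1$ in the plane and $\theo$ in the Neumann half-plane. Minimizers in $\Omega_\eps$ exist, are smooth in a suitable gauge, and satisfy $n\le\lambda$ and
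\begin{equation}\label{eq:GLeq}
-\nA^2\psi=(\lambda-n)\psi,\qquad\gamma^2\nabla^\perp B=-2\jv ,
\end{equation}
with the magnetic Neumann condition and $B=1$ on the boundary.

\section{Main Results}\label{sec:results}

\subsection{Statements}

By a \emph{ground state} in the half-plane we mean a smooth pair $(\psi,\A)$ on $\overline{\R^2_+}$, with $|\psi|^2\le\lambda$, whose energy is not lowered by any $H^1$ perturbation of bounded support. No decay or periodicity is assumed.

\begin{teo}[\textbf{One-dimensional symmetry and uniqueness}]\label{teo:sym}\mbox{}\\
Let $\gamma>0$ and assume~\eqref{eq:regime}.
\begin{enumerate}
\item If $\lambda>\theo$, then $\eone<0$ and~\eqref{eq:1D} has exactly one minimizer $(f_0,a_0)$ with $f_0\ge0$. It satisfies $f_0>0$ on $[0,\infty)$. If $\lambda\le\theo$, then $\eone=0$ and every minimizer has $f=0$ and $a'=1$. In that case we set $f_0:=0$ and $a_0:=t-\sqrt{\theo}$.
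\item Every ground state in the half-plane is gauge equivalent to $(f_0(t),-a_0(t)\es)$.
\end{enumerate}
\end{teo}

To state the consequences for bounded samples, let $d(x):=\dist(x,\dd\Omega_\eps)$ and
\[
E_{\rm corr}:=2\int_0^\infty\diff t\;t\,\big(f_0'^2-a_0^2f_0^2\big),\qquad a_\infty:=\lim_{t\to\infty}(a_0(t)-t).
\]

\begin{teo}[\textbf{Energy, density and winding number in large samples}]\label{teo:large}\mbox{}\\
Assume~\eqref{eq:regime}. As $\eps\to0$,
\begin{equation}\label{eq:energy}
E_\eps=\frac{|\dd\Omega|}{\eps}\,\eone-2\pi E_{\rm corr}+o(1),
\end{equation}
and any minimizers $(\psi_\eps,\A_\eps)$ satisfy
\begin{equation}\label{eq:uniform}
\big\||\psi_\eps|-f_0(d)\big\|_{L^\infty(\Omega_\eps)}+\big\|\curl\A_\eps-a_0'(d)\big\|_{L^\infty(\Omega_\eps)}\longrightarrow0 .
\end{equation}
If moreover $\lambda>\theo$, then
\begin{equation}\label{eq:degree}
2\pi\deg(\psi_\eps,\dd\Omega_\eps)=\frac{|\Omega|}{\eps^2}+\frac{a_\infty|\dd\Omega|}{\eps}+o(\eps^{-1}).
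\end{equation}
\end{teo}

Formula~\eqref{eq:uniform} is the analogue of Pan's conjecture at fixed $\kappa$. For $\lambda>\theo$ it excludes vortices and normal gaps at any bounded distance from the boundary.

\begin{teo}[\textbf{The Saint-James--de Gennes phase diagram}]\label{teo:phase}\mbox{}\\
Fix $\kappa>0$ and $H>0$, and let $\eps$ be small enough. If $H>\max\{\Hc,\Hcc/\theo\}$, every minimizer has $\psi_\eps\equiv0$. If $H<\max\{\Hc,\Hcc/\theo\}$, no minimizer has $\psi_\eps\equiv0$.
\end{teo}

\begin{rem}[Type I and type II]
The substance of these results is the case $\kappa<1/\sqrt2$. For $\kappa\ge1/\sqrt2$ the lower bound is a short adaptation of the argument of~\cite{CR1}. The only numerical information we use about $\theo$ is $1/2<\theo<1$.
\end{rem}

\begin{rem}[Scope]
Estimate~\eqref{eq:uniform} is obtained by compactness and, unlike its counterpart in~\cite{CR2}, has no rate. We do not describe the minimizers for $H\le\max\{\Hc,\Hcc\}$.
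\end{rem}

\subsection{Sketch of proof}

Let $M=nQ$, where $Q$ is any locally Lipschitz function, and define
\begin{equation}\label{eq:V}
V(n,m):=-\lambda n+\frac{n^2}2+m-\frac{m^2}{2\gamma^2}.
\end{equation}
Where $n>0$ we have $|\nA\psi|^2=|\nabla n|^2/(4n)+|\jv|^2/n$ and $\curl(\jv/n)=-B$. Completing two squares gives
\begin{equation}\label{eq:identity}
e=\curl(Q\jv)+\frac{|\nabla n|^2-|\nabla M|^2}{4n}+V(n,M)+\frac{|\jv-\frac12\nabla^\perp M|^2}{n}+\frac{\gamma^2}2\Big(B-1+\frac M{\gamma^2}\Big)^2 .
\end{equation}
This also holds almost everywhere on $\{n=0\}$, if the two quotients by $n$ are read as $0$. Now take $M=M(t,n)$ with $|\dd_nM|\le1$. Then the $s$-derivatives in the second term have a good sign, and what remains is a scalar functional of $n(s,\cdot)$ for each $s$. We need an $M$ for which this functional is bounded below by $\eone$.

The choice $M=n$ is Bogomol'nyi's identity~\cite{Bog}. The decoupling of~\cite{LM}, as used in~\cite{CR1,CR2}, corresponds to $M=q_0(t)n$ with $q_0=\gamma^2(1-a_0')/f_0^2$, and the positivity of the cost function in those papers corresponds to $q_0\le1$. At finite $\kappa$ this choice leaves the term
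\[
\tfrac12\big(1-q_0^2/\gamma^2\big)(n-f_0^2)^2 .
\]
Since $q_0\to1$ as $t\to\infty$, its coefficient changes sign for every type-I material.

We therefore let $M$ be nonlinear in $n$. We cover the strip $\{t\ge0,\ 0\le n\le\lambda\}$ by graphs of solutions of the 1D equations and take for $M$ their magnetization. This is a field of extremals~\cite{GH} for a min-max problem, in which $M$ acts as a feedback strategy~\cite{Is}. We must show that the graphs do not cross and that $|\dd_nM|\le1$. The main tool is Lemma~\ref{lem:key}: for an explicit weight, the weighted momentum of a solution obeys an equation that is monotone in the amplitude. The same lemma gives uniqueness for~\eqref{eq:1D} and excludes a first order transition.

Section~\ref{sec:1D} analyses the 1D equations and Section~\ref{sec:lower} constructs $M$. In Section~\ref{sec:density} we classify the ground states and pass to large samples by blow-up.

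\section{Effective Problem and Auxiliary Functions}\label{sec:1D}

Throughout this section $\theo\le\lambda<\min\{1,\gamma\}$. Smaller values of $\lambda$ will be reached by scaling.

\subsection{The 1D equations}

The variational equations of~\eqref{eq:1D} are
\begin{equation}\label{eq:EL}
-f''+a^2f=(\lambda-f^2)f,\qquad\gamma^2a''=2af^2,\qquad f'(0)=0,\quad a'(0)=1 .
\end{equation}
For $f>0$ put $n=f^2$, $m=\gamma^2(1-a')$, $q=m/n$ and $y=f'/f$. The quantity $f'^2-a^2f^2-V(n,m)$ is constant. When it vanishes we obtain
\begin{equation}\label{eq:sys}
\begin{gathered}
n'=2yn,\qquad q'=-2(a+qy),\qquad y'=a^2-y^2-\lambda+n,\qquad a'=B:=1-qn/\gamma^2,\\
y^2-a^2=U:=q-\lambda+\tfrac12nh,\qquad h:=1-q^2/\gamma^2 .
\end{gathered}
\end{equation}
Note that $V=nU$. A solution of~\eqref{eq:sys} is called a \emph{trajectory}. The constraint in the second line is preserved by the flow of the first. We allow $n\equiv0$, which is the linearized problem, and denote by $\hat n$ any positive solution of $\hat n'=2y\hat n$.

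We shall use the auxiliary functions
\[
m=qn,\qquad P:=n+m,\qquad\alpha:=a-y,\qquad\beta:=-a-y,\qquad\sigma:=-y-qa .
\]
The following identities are direct consequences of~\eqref{eq:sys}:
\begin{gather}
\alpha\beta=U,\qquad q'=(1+q)\beta-(1-q)\alpha,\qquad2\sigma=(1+q)\beta+(1-q)\alpha,\label{eq:id1}\\
\alpha'=U+\lambda-n+B=1+q-\frac{n(\gamma^2+2q+q^2)}{2\gamma^2},\qquad\beta'=U+\lambda-n-B,\label{eq:id2}\\
m'=-2an,\qquad P'=-2\alpha n,\qquad y'=\frac n2\Big(1+\frac{q^2}{\gamma^2}\Big)-q,\qquad\sigma'+2y\sigma=-2U-\frac{nh}2,\label{eq:id3}\\
q''+2yq'=G:=G_1-2(1-q^2),\qquad G_1:=\gamma^{-2}nq(2-\gamma^2-q^2).\label{eq:id4}
\end{gather}
In particular $q'^2/4=\sigma^2-(1-q^2)U$. Also,
\begin{equation}\label{eq:U0}
U=0\quad\Longrightarrow\quad\gamma^2B^2=\gamma^2-\lambda^2+(\lambda-n)^2 .
\end{equation}

A trajectory is \emph{admissible} on an interval if $0\le n\le\lambda$, $q\ge0$ and $B>0$ there. Lemma~\ref{lem:tail} provides a family $X_\xi$, $\xi\ge0$, of trajectories that decay as $t\to\infty$, with $n$ asymptotically proportional to $\xi$. A \emph{reference trajectory} is a translate of some $X_{\xi_0}$ which is admissible with $n<\lambda$ on $[0,\infty)$, and has $q(0)=y(0)=0$ and $a(0)<0$.

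Using Lemma~\ref{lem:exist} we fix a reference trajectory $(n_0,q_0,y_0,a_0)$. For $\lambda>\theo$ it comes from a minimizer of~\eqref{eq:1D}, and for $\lambda=\theo$ it has $\xi_0=0$. In both cases
\begin{equation}\label{eq:E0}
E_0:=\fone[\sqrt{n_0},a_0]=2\int_0^\infty\diff t\,V(n_0,m_0).
\end{equation}

\begin{lem}[\textbf{Signs along decaying trajectories}]\label{lem:signs}\mbox{}\\
Let $X_\xi$ be admissible on $[t_1,\infty)$. On this interval $\beta>0$ and $q<1$, and $\alpha$ has at most one zero, where $\alpha'>0$. If $\gamma<1$ and this zero exists, then $q'>0$ on $[t_1,\infty)$.
\end{lem}

\begin{proof}
Formula~\eqref{eq:U0} implies $B>\lambda-n$ where $U=0$. For $\gamma\le1$ this is clear. For $\gamma\ge1$ it follows from $1-B^2\le\lambda^2-(\lambda-n)^2$. By~\eqref{eq:id2}, $\beta'<0$ at any zero of $\beta$ and $\alpha'>0$ at any zero of $\alpha$. Both functions are positive for large $t$, which gives the claims about them. Since $(\hat n(1-q))'=-2\hat n\beta$ and $\hat n(1-q)\to0$, we get $q<1$.

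Where $\alpha\le0$, \eqref{eq:id1} gives $q'>0$. Where $\alpha\ge0$ we have $y<0$, and differentiating~\eqref{eq:id4} gives
\[
(q')''+2y(q')'-2\big[q(1+2B)+n(\gamma^{-2}-1)\big]q'=2yG_1\le0 .
\]
As $q'>0$ at the zero of $\alpha$ and for large $t$, the strong maximum principle concludes the proof.
\end{proof}

\subsection{A monotonicity property}

\emph{In the rest of Section~\ref{sec:1D} we assume $\gamma<1$}, so that $1/2<\lambda<\gamma<1$. Define
\begin{gather*}
\mu:=\gamma-\lambda,\qquad\nu:=\frac{1-\gamma}{2\gamma}<\frac12,\qquad p:=\frac P{\gamma+\gamma^2},\\
W(q):=\tfrac12(\gamma+\gamma^2)h,\qquad F(q):=(1+q)(q-\lambda)+W=(1+q)\mu-\nu(q-\gamma)^2 .
\end{gather*}
Then
\begin{equation}\label{eq:UF}
U=\frac{F-(1-p)W}{1+q}=\mu+\tfrac12(q-\gamma)\big(B+1-n/\gamma\big).
\end{equation}
Let $q_*\in[0,\gamma)$ be the smallest $q\ge0$ with $F(q)\ge0$. By concavity, $F>0$ on $(q_*,\gamma]$. At admissible points $P<\lambda+\gamma^2$. Using~\eqref{eq:UF}, or $U=n/2-\lambda$ when $q=q_*=0$, we find at such points
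\begin{equation}\label{eq:Usign}
p<1,\qquad U<0\ \text{ if }q\le q_*,\qquad U>0\ \text{ if }q\ge\gamma .
\end{equation}

Our analysis is based on the weighted momentum $z$ and on the function $\Gamma$ given by
\[
\omega:=3-2p,\qquad\Lambda:=\frac{\sqrt\omega}{1-p},\qquad z:=\Lambda\sigma,\qquad\Gamma:=\frac{(1-q)\alpha^2}{\omega}+F(q).
\]
When $q'>0$, the number $u:=(1-q)\alpha=\sigma-q'/2$ is the smaller root of
\begin{equation}\label{eq:root}
u^2-2\sigma u+(1-q^2)U=0 .
\end{equation}
All our quantities are thus smooth functions of $(q,z,p)$ on the set where $0\le q<1$, $0\le p<1$ and $\sigma^2>(1-q^2)U$. We write $D:=p\,\dd_p$ for the derivative at fixed $(q,z)$. Then $D\Lambda=K\Lambda$ and $D\sigma=-K\sigma$, where
\[
K:=\frac p{1-p}-\phi,\qquad\phi:=\frac p\omega .
\]
These functions satisfy
\begin{equation}\label{eq:K}
K-\phi=\frac p{(1-p)\omega},\qquad K(1-\phi)=\phi(2+\phi),\qquad DK=K^2+3\phi K+2\phi .
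\end{equation}

\begin{lem}[\textbf{Monotonicity in the amplitude}]\label{lem:key}\mbox{}\\
Along a trajectory with $q'>0$ one has $\diff z/\diff q=\Phi(q,z,p)$, where
\begin{equation}\label{eq:Phi}
(1-q^2)\Phi:=(1-q)z-\Lambda(u+Du).
\end{equation}
Suppose that $p>0$ and $\Gamma>0$, and that either $\sigma\ge0$, or $U<0$ and $q\le\gamma$. Then $D\Phi<0$.
\end{lem}

\begin{proof}
We have $DU=D^2U=nh/2$. Applying $D$ to~\eqref{eq:root} gives
\begin{equation}\label{eq:Du}
q'Du=2K\sigma u+(1-q^2)DU .
\end{equation}
Along a trajectory, $p'=-2pu/(1-q^2)$ and $2y=-2u/(1-q^2)-q'/(1+q)$. So~\eqref{eq:id3} yields
\[
(1-q^2)z'/\Lambda=-(1-q^2)(2U+DU)+2(1-K)\sigma u+(1-q)\sigma q' .
\]
By~\eqref{eq:root} and~\eqref{eq:Du} the right side equals $q'[(1-q)\sigma-u-Du]$. This proves~\eqref{eq:Phi}.

Next we apply $D$ to~\eqref{eq:Du}, use $Dq'=-2K\sigma-2Du$, and subtract~\eqref{eq:Du}:
\[
q'(D^2u-Du)=2(Du)^2+4K\sigma Du+2\sigma u(DK-K^2-K).
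\]
Hence $\mathcal R:=-(1-q^2)q'\Lambda^{-1}D\Phi$ is given by
\[
\mathcal R=q'\big[Ku+(2+K)Du\big]+2(Du)^2+4K\sigma Du+2\sigma u(DK-K^2-K).
\]
Substitute $Du=v-\phi u$. By~\eqref{eq:K}, the terms without $v$ add up to $\phi^2u(q'+2u-2\sigma)=0$. Therefore
\begin{equation}\label{eq:factor}
\mathcal R=v\,\big[2v+(2+K)q'+4K\sigma-4\phi u\big].
\end{equation}
From~\eqref{eq:Du}, \eqref{eq:root}, \eqref{eq:UF} and $(1+q)DU=pW$ we obtain
\[
q'v=(1-q^2)\big[DU+(K+\phi)U\big]+(K-\phi)u^2=\frac{p(1-q)}{1-p}\,\Gamma>0 .
\]

It remains to see that the bracket in~\eqref{eq:factor} is positive. It equals $2v+(2+K+2\phi)q'+4(K-\phi)\sigma$, which settles the case $\sigma\ge0$. If $\sigma<0$, $U<0$ and $q\le\gamma$, then $u<0$, $2|\sigma|\le q'\le2|u|$ and $DU\ge0$. Hence $Du\ge K|\sigma|$ by~\eqref{eq:Du}, and the bracket equals
\[
2Du+2\phi|u|+(2+K)q'-4K|\sigma|\ge2q'>0.\qedhere
\]
\end{proof}

In the next lemma $z_0(q)$ and $p_0(q)$ are the values on the reference trajectory at level $q$. They are well defined because $q_0'>0$ by Lemma~\ref{lem:signs}.

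\begin{lem}[\textbf{Positivity of $\Gamma$}]\label{lem:Gamma}\mbox{}
\begin{enumerate}
\item If $X_\xi$ is admissible with $q'>0$ on $[t_1,\infty)$, then $\Gamma>0$ at all $t\ge t_1$ where $q\ge q_*$.
\item For $0\le q<q_*$ and any $p\in[0,1)$, the inequality $\Gamma>0$ is equivalent to
\[
z<z_*(q):=\tfrac12(W+2F)\sqrt{(1-q)/|F|}.
\]
Moreover $z_0(q)<z_*(q)$.
\end{enumerate}
\end{lem}

\begin{proof}\mbox{}

\step{Step 1. The region $q\ge q_*$.} For $q_*\le q\le\gamma$ the claim is clear, since $F>0$ on $(q_*,\gamma]$ and $\alpha\ne0$ at $q_*$ by~\eqref{eq:Usign}. As $t\to\infty$, Lemma~\ref{lem:tail} gives
\[
\Gamma\to\tfrac23(1-\lambda)+2\mu-\nu(1-\gamma)^2>0 .
\]
So it suffices to show that $\Gamma'<0$ at any zero of $\Gamma$ with $q>\gamma$.

At such a point $\alpha>0$, and $N:=-F=(1-q)\alpha^2/\omega>0$. From~\eqref{eq:id1}--\eqref{eq:id3},
\[
\alpha q'=-(4-2p)N-(1-p)W,\qquad\alpha'=1+q-p\Big(\frac W{1+q}-W_q\Big),\qquad p'=-\frac{2p\alpha}{1+q}.
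\]
Consequently
\[
\alpha\Gamma'=\big[(4-2p)N+(1-p)W\big]\Big(N_q+\frac N{1-q}\Big)+2N\alpha'-\frac{4pN^2}{1-q^2}.
\]
The right side is affine in $p$. It vanishes at $p=1$, where $\alpha'=N/(1+q)-N_q$. Thus
\[
\alpha\Gamma'=(1-p)\,\mathcal T,\qquad\mathcal T:=(4N+W)\Big(N_q+\frac N{1-q}\Big)+2(1+q)N .
\]
With $x:=q-\gamma\in(0,\frac12)$ we have $N\le\nu x^2$, $N_q\ge2N/x$ and $W=-x\,[1+\gamma+(1+\nu)x]$. Hence
\begin{align*}
-\frac{\mathcal T}N&\ge\big[1+\gamma+(1-3\nu)x\big]\Big(2+\frac x{1-q}\Big)-2(1+q)\\
&=\frac x{1-q}\big[1+\gamma-6\nu(1-\gamma)+(1+3\nu)x\big].
\end{align*}
This is positive because $6\nu(1-\gamma)<3/2<1+\gamma$.

\step{Step 2. The region $q<q_*$.} Here $F<0$ and $U<0$. By~\eqref{eq:root}, $|u|$ is the positive root of
\[
x^2+2\sigma x=(1-q)\big[|F|+(1-p)W\big].
\]
The inequality $\Gamma>0$ says that $|u|>x_0:=\sqrt{(1-q)\omega|F|}$. This means that at $x=x_0$ the left side is smaller than the right side. Since $\omega=1+2(1-p)$, it is the condition $z<z_*$.

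Consider the trajectory with $n\equiv0$, $q(0)=y(0)=0$ and $a(0)=-\sqrt\lambda$. While $q\le q_*$ it has $\alpha<0<\beta$ and $q'\ge2\sqrt{(1-q^2)|U|}\ge c$, so it reaches $q_*$. Since $y'=-q$, we have $y\le0$, hence $|\alpha|\le\beta$ and $q'\le2\beta$. Together with $\beta'=-(1-q)$ this gives $\diff\beta^2/\diff q\le-(1-q)$. Therefore
\[
\beta^2\le\gamma-\frac q2\le\frac{1-q}{3\nu},
\]
where the second inequality is checked at $q=0$ and $q=\gamma$. Since $\alpha=(q-\lambda)/\beta$,
\[
\Gamma\ge\nu(\lambda-q)^2+F\ge\mu\,[1+q-2\nu(\gamma-q)]>0 .
\]
So the function $z_{\rm lin}(q)$ of this trajectory is smaller than $z_*$. By Lemma~\ref{lem:key},
\[
\diff z_{\rm lin}/\diff q=\Phi(q,z_{\rm lin},0)\ge\Phi(q,z_{\rm lin},p_0(q)).
\]
Both $z_{\rm lin}$ and $z_0$ vanish at $q=0$. By comparison, $z_0\le z_{\rm lin}<z_*$.
\end{proof}

\subsection{Trajectories coming from infinity}

We follow $X_\xi$ backwards in time up to its \emph{entry point}. For $\xi\le\xi_0$ this is the point where $q=0$. For $\xi>\xi_0$ it is the first point met where $q=q_*$ or $n=\lambda$. We denote by $\delta$ the derivative in $\xi$ at fixed $q$. Where $\delta n>0$, the pair $(P,q)$ is a local coordinate system on the family, so $P'$ and $q'$ are functions of $(P,q)$. We set $Z:=\dd_q(P')$ in these coordinates.

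\begin{pro}[\textbf{Ordering of the decaying trajectories}]\label{pro:tail}\mbox{}\\
There is $\xi_+\in(\xi_0,\infty)$ with the following properties.
\begin{enumerate}
\item For $0\le\xi\le\xi_+$ the entry point exists, and from it onwards $X_\xi$ is admissible with $q'>0$. If $\xi>0$, it also satisfies
\begin{equation}\label{eq:order}
\delta n>0,\qquad\delta z>0,\qquad\delta q'<0,\qquad Z<0 .
\end{equation}
\item As $\xi$ increases from $\xi_0$ to $\xi_+$, the entry point starts on the reference trajectory and moves along $\{q=q_*\}$ with $n$ increasing to $\lambda$. It then moves along $\{n=\lambda\}$ with $q$ increasing, and $y<0$ at these entry points.
\item On $X_{\xi_+}$, the function $\alpha$ vanishes at the entry point and is positive afterwards.
\end{enumerate}
\end{pro}

\begin{proof}\mbox{}

\step{Step 1. Propagation of the inequalities.} We show that~\eqref{eq:order} holds on any half-line on which $X_\xi$, $\xi>0$, is admissible with $q'>0$ and $\Gamma>0$. There, $\sigma\le0$ implies $\alpha<0$, hence $U<0$ and $q<\gamma$. So $D\Phi<0$ by Lemma~\ref{lem:key}.

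Put $\ell:=\delta n/n$. We linearize the equations
\[
\frac{\diff z}{\diff q}=\Phi,\qquad\frac{\diff\log n}{\diff q}=\frac{q-2\sigma/q'}{1-q^2},\qquad\frac{\diff q'}{\diff q}=\frac G{q'}-2y,
\]
and use the linearized constraint $2\sigma\,\delta y=a\,\delta q'-\frac12nh\ell$. With a smooth coefficient $k_1$, this gives
\begin{gather}
\frac{\diff\,\delta z}{\diff q}=(D\Phi)\,\ell+\Phi_z\,\delta z,\qquad\frac{\diff\ell}{\diff q}=k_1\ell+\frac{8U}{\Lambda q'^3}\,\delta z,\label{eq:lin1}\\
\frac{\diff\,\delta q'}{\diff q}=\Big(\frac{nh}{2\sigma}+\frac{G_1}{q'}\Big)\ell-\Big(\frac a\sigma+\frac G{q'^2}\Big)\delta q'\qquad\text{where }\sigma>0.\label{eq:lin2}
\end{gather}
From $q'^2/4=\sigma^2-(1-q^2)U$ we also get
\begin{equation}\label{eq:lin3}
q'\,\delta q'=4\sigma\Lambda^{-1}\delta z-\big[4K\sigma^2+(1-q^2)nh\big]\ell .
\end{equation}
The coefficient of $\ell$ in~\eqref{eq:lin2} is positive. This is clear for $q\le\gamma$. For $q>\gamma$ we have $h<0$ and $q'<2\sigma$, and it follows from
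\[
nh+G_1=\gamma^{-2}n(1-q)(\gamma^2+2q+q^2)>0 .
\]

Consider first large $t$. By Lemma~\ref{lem:tail}, $\ell\to1/\xi$, while $\delta z$ and $\delta q'$ tend to $0$. We have $\Phi_z>0$, because $(1-q^2)\Phi_z=1-q+2u/q'$ up to a term of Gaussian decay. We have $a/\sigma+G/q'^2<0$, because the first term is $\OO(t^2)$ and the second is $\sim-2t^4/(1-\lambda)$. If $\delta z\le0$ at some large time, \eqref{eq:lin1} would make it strictly decreasing from then on, which is incompatible with its limit. So $\delta z>0$ for large $t$. In the same way~\eqref{eq:lin2} gives $\delta q'<0$.

Suppose that one of the first three inequalities in~\eqref{eq:order} fails, and take the largest $q$ where this happens.
\begin{itemize}
\item If $\ell=0$, then $\delta z>0$ by uniqueness for the linear system~\eqref{eq:lin1}. For $U<0$ we get $\diff\ell/\diff q<0$, which is impossible. For $U\ge0$ we have $\sigma>0$, and~\eqref{eq:lin3} gives $\delta q'>0$, which is also impossible. Hence $\ell>0$.
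\item If $\delta z=0$, then $\diff\,\delta z/\diff q<0$ by~\eqref{eq:lin1}, which is impossible.
\item The case $\delta q'=0$ is excluded by~\eqref{eq:lin2} if $\sigma>0$, and by~\eqref{eq:lin3} if $\sigma\le0$.
\end{itemize}

Finally, \eqref{eq:id2} and~\eqref{eq:id3} give $P''=P'^2/(2n)+2n(n-\lambda-B)$. Differentiating in $q$ at fixed $P$,
\[
Z'=k_2Z+\frac{2n}{1+q}\big[\alpha^2+B+\lambda-n+(\gamma^{-2}-1)n\big],
\]
with $k_2$ smooth. So $Z'>0$ at any zero of $Z$. For large $t$,
\[
q'Z/P=(P'/P)'-P'\dd_P(P'/P)\longrightarrow-2 ,
\]
since $P'/P=-2\alpha/(1+q)$ and $\delta\alpha$ has Gaussian decay. Hence $Z<0$ on the whole half-line.

\step{Step 2. The region $\alpha\ge0$.} Let $I$ be the set of $\xi\ge0$ for which $\alpha$ has a zero $t_\xi$, and $X_\xi$ is admissible with $n<\lambda$ on $[t_\xi,\infty)$. On this half-line $U\ge0$, so $q>q_*$ and Step~1 applies. The set $I$ is relatively open and contains $\xi_0$.

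The three terms of $\alpha'=U+(\lambda-n)+B$ are non-negative on $[t_\xi,\infty)$, and by~\eqref{eq:U0} they cannot vanish together. So $c\le\alpha'\le C$ uniformly in $\xi\in I$. Since $n'=-(\alpha+\beta)n$,
\[
m\le n\le\lambda e^{-c(t-t_\xi)^2/2}.
\]
Moreover $|\beta'|\le C$, and $\beta=U/\alpha\le C$ at $t_\xi+1$. Hence $\beta$ and $a$ are bounded at $t_\xi$. By~\eqref{eq:fixed}, $a(t_\xi)=t_\xi+\gamma^{-2}\int_{t_\xi}^\infty m$, so $t_\xi$ is bounded. The last assertion of Lemma~\ref{lem:tail} then shows that $I$ is bounded.

By these bounds, at a limit point of $I$ the trajectory still reaches a zero $t_\xi$ of $\alpha$, with $n\le\lambda$, $q\ge0$ and $B\ge0$. In fact $B>0$. At $t_\xi$ this follows from~\eqref{eq:U0}, and a later zero would be a double zero of a non-trivial solution of $B''-2yB'=2nB/\gamma^2$. As $n$ is non-increasing, a limit point outside $I$ must have $n(t_\xi)=\lambda$.

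Since $P'(t_\xi)=0$, the derivative of $P(t_\xi)$ in $\xi$ is $\delta P>0$. By~\eqref{eq:U0}, $P$ is an increasing function of $n$ on $\{U=0\}$. So $n(t_\xi)$ increases on each component of $I$, and cannot tend to $\lambda$ at a left endpoint. We conclude that $I=[0,\xi_+)$ and $n(t_{\xi_+})=\lambda$. This proves item~3.

\step{Step 3. The region $\alpha<0$.} For $t<t_\xi$, and as long as the trajectory is admissible, we have $|y|<-a$. Going backwards, $m$ decreases, $B\le1$ and $|a|$ increase, and $q'\ge2(1-q)|a|$. So the trajectory reaches $q=0$ or $n=\lambda$ in finite time. If it reaches $n=\lambda$, then $y<0$ there, since $y=0$ would give $y'=a^2>0$ and a local minimum of $n$.

For $\xi>\xi_0$, Lemma~\ref{lem:Gamma} gives $\Gamma>0$ up to the entry point, so Step~1 applies. Both lines $q=q_*$ and $n=\lambda$ are crossed transversally, so the entry point is continuous in $\xi$. On the first line $n$ has the derivative $\delta n>0$. On the second line $q$ has the derivative $-q'\delta n/n'>0$. This proves item~2.

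For $\xi\le\xi_0$, let $q_1\le\gamma$ be the infimum of the levels $q\ge0$ down to which all these trajectories satisfy $n<\lambda$ and $\Gamma>0$. Step~1 gives $p\le p_0(q)$ and $z\le z_0(q)$ for $q>q_1$, and hence at $q_1$. By Lemma~\ref{lem:Gamma}, both strict inequalities still hold at $q_1$. Since $[0,\xi_0]$ is compact, $q_1=0$, and item~1 follows.
\end{proof}

\subsection{Trajectories leaving the boundary}

For $\xi>\xi_0$ we have no control on $\Gamma$ below $q_*$, and we use a second family there. Assume $q_*>0$. Let $Y_\eta$ be the trajectory with
\[
n(0)=\eta,\qquad q(0)=y(0)=0,\qquad a(0)=-\sqrt{\lambda-\eta/2}.
\]
For $\eta_0:=n_0(0)$ this is the reference trajectory.

\begin{pro}[\textbf{Ordering of the Neumann trajectories}]\label{pro:wall}\mbox{}\\
There is $\eta_1>\eta_0$ such that, for $\eta\in[\eta_0,\eta_1]$, the trajectory $Y_\eta$ reaches $q=q_*$ and is admissible with $\alpha<0<\beta$ until then. On this part of the trajectory, for $t>0$,
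\[
\dot P>0,\qquad\dot q<0,\qquad z\le z_0(q).
\]
The trajectory $Y_{\eta_1}$ arrives at $q_*$ with $n=\lambda$ or with $\sigma=0$.
\end{pro}

\begin{proof}\mbox{}

\step{Step 1. The sign of $\sigma$.} Consider $Y_\eta$ as long as it is admissible with $\alpha<0<\beta$. Then $a<0$, $q'>0$ and $q<\gamma$. By~\eqref{eq:id3},
\[
(\hat n\sigma)'=\hat nh\varrho,\qquad\varrho:=2(\lambda-q)/h-\tfrac32n .
\]
The function $(\lambda-q)/h$ has negative derivative on $[0,\gamma)$. Where $\sigma\le0$ we have $y\ge0$, so $\varrho'<0$ there. Suppose that $\sigma(t_1)\le0$ for some $t_1>0$, and let $[t_2,t_1]$ be the largest interval ending at $t_1$ on which $\sigma\le0$. Then $\sigma(t_2)=0$ and $\varrho(t_2)\le0$. It follows that $\varrho<0$ and $\sigma<0$ for all $t>t_2$. Thus, if $\sigma>0$ at some time, it is positive at all earlier $t>0$. This applies to the reference trajectory, which has $\sigma>0$ at the zero of $\alpha$.

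\step{Step 2. Definition of $\eta_1$.} Let $\eta_1$ be the first $\eta\ge\eta_0$ for which $Y_\eta$ fails to reach $q_*$ with $n<\lambda$ throughout and $\sigma>0$ on arrival. These conditions are open and hold at $\eta_0$, so $\eta_0<\eta_1\le\lambda$. While $n\le\lambda$ and $q\le q_*$ we have $U\le-c$, hence $q'\ge c$ and $|y|\le|a|$. So $Y_{\eta_1}$ also reaches $q_*$, with $n\le\lambda$. It cannot touch $n=\lambda$ earlier, for then $y=0$ and $y'=a^2>0$. This proves the last assertion. By Step~1, $\sigma\ge0$ along all these trajectories.

\step{Step 3. The inequalities.} At $t=0$ we have $\dot n=\dot P=1$ and $\dot q=\dot y=0$. The equations
\[
\dot n'=2y\dot n+2n\dot y,\qquad\dot y'=\tfrac12(1+q^2/\gamma^2)\dot n-B\dot q
\]
show that $\dot n>0$ and $\dot y\ge0$ as long as $\dot q\le0$. At a zero of $\dot q$, the linearized constraint reads $a\dot q'=2\sigma\dot y+\frac12h\dot n$, so $\dot q'<0$. Hence $\dot q<0$ for all $t>0$.

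At a zero of $\dot P$ we have $n>0$ and $\dot m=-\dot n$. The linearized constraint then reads
\[
2|a|\dot\alpha=2\alpha\dot y-\alpha'\dot n/n .
\]
By~\eqref{eq:id2} and $n\le\gamma$, we have $2\gamma\alpha'\ge(\gamma-q)(2-\gamma+q)>0$. So $\dot\alpha<0$, and $\dot P'=-2(\alpha\dot n+n\dot\alpha)>0$. Therefore $\dot P$ has no first zero.

At fixed $q$, the derivative of $P$ in $\eta$ is $\dot P-P'\dot q/q'>0$, so $p(q)\ge p_0(q)$. Lemmas~\ref{lem:key} and~\ref{lem:Gamma} give $\diff z_0/\diff q\ge\Phi(q,z_0,p(q))$. By comparison, $z\le z_0$.
\end{proof}

\section{Energy Lower Bound}\label{sec:lower}

The goal of this section is the following inequality.

\begin{pro}[\textbf{Lower bound on a half-strip}]\label{pro:lower}\mbox{}\\
Assume~\eqref{eq:regime}. There are a locally Lipschitz function $Q:[0,\infty)\times[0,\lambda]\to[0,1)$ and a continuous function $\vartheta\ge0$, positive for $n<\lambda$, with the following property. Let $(\psi,\A)$ be smooth on $[s_1,s_2]\times[0,\infty)$, with $n\le\lambda$, and with $\psi$, $\nA\psi$ and $B-1$ decaying exponentially. Then
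\begin{equation}\label{eq:lower}
\iint e\ \ge\ (s_2-s_1)\eone+\Big[\int_0^\infty\diff t\,Q(t,n)\,j_t\Big]_{s_1}^{s_2}+\iint\mathcal N,
\end{equation}
where
\[
\mathcal N:=\vartheta(t,n)|\dd_sn|^2+\tfrac12\gamma^2\big(B-1+\gamma^{-2}nQ(t,n)\big)^2 .
\]
\end{pro}

\subsection{Construction of the calibration}

\begin{lem}[\textbf{Lower bound for the scalar functional}]\label{lem:cal}\mbox{}\\
Let $\theo\le\lambda<\min\{1,\gamma\}$. There is a locally Lipschitz $Q:[0,\infty)\times[0,\lambda]\to[0,1)$, with $Q(0,\cdot)=0$, such that $M:=nQ$ has the following properties.
\begin{enumerate}
\item $|\dd_nM|\le1$, and $|\dd_nM|$ is bounded away from $1$ on compact subsets of $\{n<\lambda\}$.
\item Let $n(t)\in[0,\lambda]$, with $\sqrt n$ Lipschitz and of bounded support, and let $m(t)=M(t,n(t))$. Then
\begin{equation}\label{eq:scalar}
\int_0^\infty\diff t\,L\ge E_0,\qquad L:=\frac{n'^2-m'^2}{4n}+V(n,m).
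\end{equation}
\end{enumerate}
If $\gamma\ge1$, one may add $\frac12\int h(q_0)(n-n_0)^2$ to the right side of~\eqref{eq:scalar}.
\end{lem}

\begin{proof}
Together with $Q$ we construct a function $S(t,n)$ such that $L+\frac{\diff}{\diff t}S(t,n(t))\ge0$ for every path.

\step{Step 1. Two identities.} Suppose that a region of the $(t,n)$ plane is covered by the graphs of a one-parameter family of trajectories with $\dot n>0$. We call these graphs \emph{leaves}. Define $Q$, $y$ and $a$ at each point as the values of $q$, $y$ and $a$ on the leaf through it, and let $S'=-2V$ along the leaves. Using the constraint and $y'\dot n+B\dot m=n\dot U$, one finds
\[
(y\dot n+a\dot m)'=2\dot V .
\]
So $\dot S+y\dot n+a\dot m$ is constant on each leaf. If this constant is zero, then $\diff S=-y\,\diff n-a\,\diff M$. An arbitrary path has $(n',m')=2n(y,-a)+(n'-2yn)(1,\dd_nM)$, and therefore
\begin{equation}\label{eq:cal1}
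L+\frac{\diff S}{\diff t}=\big(1-(\dd_nM)^2\big)\frac{(n'-2yn)^2}{4n}.
\end{equation}
Along a curve on which $Q$ is constant we have $\diff S=\sigma\,\diff n$.

The second identity uses a single trajectory $(\bar n,\bar q,\bar y,\bar a)$ and a function $\bar S$ with $\bar S'=-2V(\bar n,\bar m)$. Set
\begin{equation}\label{eq:linear}
Q(t,n)=\bar q(t),\qquad S(t,n)=\bar S(t)+\bar\sigma(t)\,(n-\bar n(t)).
\end{equation}
Then the equation for $\sigma$ in~\eqref{eq:id3} gives
\begin{equation}\label{eq:cal2}
L+\frac{\diff S}{\diff t}=(1-\bar q^2)\frac{(n'-2\bar yn)^2}{4n}+\tfrac12h(\bar q)(n-\bar n)^2 .
\end{equation}

\step{Step 2. The case $\gamma\ge1$.} Use~\eqref{eq:linear} everywhere, with the reference trajectory and $\bar S=2\int_t^\infty V$. By Lemma~\ref{lem:signs}, $0\le q_0<1\le\gamma$. Since $S(0,n)=E_0$ and $S(t,0)\to0$, integrating~\eqref{eq:cal2} proves the lemma.

\step{Step 3. The leaves for $\gamma<1$.} Let $(t_*,n_*)$ be the time and density at which the reference trajectory has $q=q_*$. Suppose first that $q_*>0$. By Proposition~\ref{pro:wall}, the time and the density at which $Y_\eta$ arrives at $q_*$ both have positive derivative in $\eta$. So the arrival time is a function $T(n)$ of the arrival density $n\in[n_*,n_1]$, with $\diff T/\diff n>0$. Put $T_1:=T(n_1)$, and $T(n):=T_1$ for $n_1\le n\le\lambda$. If $q_*=0$, put $T\equiv0$ and omit (B) and (C) below. We define $Q$ on five regions.
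\begin{itemize}
\item[(A)] The leaves are $X_\xi$, $0\le\xi\le\xi_0$, translated so that the entry point is at time $0$.
\item[(B)] The leaves are $Y_\eta$, $\eta_0\le\eta\le\eta_1$, up to their arrival at $q_*$.
\item[(C)] Above the graph of $Y_{\eta_1}$, for $t\le T_1$, we use~\eqref{eq:linear} with this trajectory.
\item[(D)] The leaves are $X_\xi$, $\xi_0<\xi\le\xi_+$, from their entry points onwards. The one entering at $(n,q_*)$ starts at time $T(n)$. For those entering at $(\lambda,q)$, the starting time increases from $T_1$ with derivative $1/q'$ in $q$.
\item[(E)] The leaves are the translates to later times of the last leaf of (D).
\end{itemize}

We claim that in (A), (B) and (D)
\begin{equation}\label{eq:cone}
\dot P>0,\qquad\dot q\le0 .
\end{equation}
In (B) this is Proposition~\ref{pro:wall}. In (A) and (D), the pair $(\dot P,\dot q)$ solves the linearization of the flow $(P',q')$. By~\eqref{eq:order}, both off-diagonal entries $\dd_q(P')$ and $\dd_P(q')$ are negative. So~\eqref{eq:cone} is preserved forwards in time, and it suffices to check it at the entry points. On the leaf $n\equiv0$ one has $\dot P=(1+q)\dot n>0$ directly, and $\dot q\le0$ by continuity.

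The check is immediate where the starting time is constant. On $\{n=\lambda\}$, with $q$ as parameter, we get $\dot q=0$ and $\dot n=-n'/q'>0$. It remains to treat the points $(n,q_*)$ with $n_*\le n\le n_1$. We use $n$ as parameter and label the leaves of (B) and (D) by $-$ and $+$. Then
\[
\dot q_\pm=-q'_\pm\frac{\diff T}{\diff n},\qquad\dot P_\pm=1+q_*-P'_\pm\frac{\diff T}{\diff n}.
\]
Propositions~\ref{pro:tail} and~\ref{pro:wall} give $z_-\le z_0(q_*)\le z_+$, that is,
\begin{equation}\label{eq:sigmas}
\sigma_-\le\sigma_+ .
\end{equation}
At these points $\dd_\sigma u=-2u/q'>0$. Hence $P'_+\le P'_-$ and $\dot P_+\ge\dot P_->0$. This proves~\eqref{eq:cone}.

In (E) we have $(\dot P,\dot q)=(2\alpha n,-q')$. So~\eqref{eq:cone} holds there as well, except on $\{n=\lambda\}$, where $\dot P=0$ and $\dot q<0$. In all four families it follows that $\dot n=(\dot P-n\dot q)/(1+q)>0$, and
\[
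1+\dd_nM=\dot P/\dot n,\qquad\dd_nM=q+n\dot q/\dot n\le q<1 .
\]
In (C) we have $0\le\dd_nM\le q_*$.

At a time $t<t_*$, the regions (A), (B), (C) cover $[0,\lambda]$ in this order. For $t_*<t<T_1$ the order is (A), (D), (B), (C). For $t>T_1$ it is (A), (D), and eventually (E). Adjacent regions meet along a common leaf, or along the curve $t=T(n)$, on which $Q=q_*$ from both sides. Thus $Q$ is continuous and piecewise $C^1$, with locally bounded derivatives, and item~1 holds.

\step{Step 4. The function $S$.} In (A), (D) and (E) let $S:=2\int_t^\infty V$ along the leaves. In (B) let $S^-:=E_0-2\int_0^tV$, and extend $S^-$ to (C) by~\eqref{eq:linear}. The constant in Step~1 vanishes. This is seen at $t=\infty$ in the first case, and at $t=0$, where $y=\dot m=0$, in the second.

The difference $\Delta(n):=(S-S^-)(T(n),n)$ vanishes at $n_*$ by~\eqref{eq:E0}. On $[n_*,n_1]$ its derivative is $\sigma_+-\sigma_-\ge0$. If $n_1<\lambda$, then $Y_{\eta_1}$ arrives with $\sigma=0$, so on $[n_1,\lambda]$ the derivative is $\sigma_+$. This is non-negative because $z_+\ge z_0(q_*)\ge0$. Hence $\Delta$ is non-decreasing.

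Let $g(t):=0$ for $t\le t_*$, and $g(T(n)):=\Delta(n)$ for $n_*\le n\le n_1$. This is a non-decreasing Lipschitz function. We set $S:=S^-+g(t)$ in (B) and (C). Then $S$ is continuous and piecewise $C^1$, except for the upward jump $\Delta(n)-\Delta(n_1)$ at time $T_1$ for $n>n_1$. In (C) we have $h\ge0$. So~\eqref{eq:cal1} and~\eqref{eq:cal2} give $L+\diff S/\diff t\ge0$ almost everywhere along any path. At almost every time spent on an interface the path is tangent to it, and the formula from either side applies.

Finally $S(t,0)=0$, and $S(0,n)\ge E_0$. Indeed, $S(0,\cdot)=E_0$ in (B) and (C). Elsewhere its derivative $\sigma$ has the sign of $n-n_0(0)$, by~\eqref{eq:order}. Integrating in $t$ gives~\eqref{eq:scalar}.
\end{proof}

\subsection{Conclusion of the lower bound}

\begin{proof}[Proof of Proposition~\ref{pro:lower} and of Theorem~\ref{teo:sym}, item 1]
Let first $\lambda\ge\theo$. We insert $Q(t,n(s,t))$ in~\eqref{eq:identity} and integrate. The side $t=0$ gives no contribution, since $Q$ vanishes there. By item~1 of Lemma~\ref{lem:cal}, the $s$-derivatives contribute at least $\vartheta|\dd_sn|^2$ for a suitable $\vartheta$. We apply item~2 for each $s$. This proves~\eqref{eq:lower}, with $E_0$ in place of $\eone$, when $\psi$ has bounded support. The general case follows by cutting off $\psi$ at a height that tends to infinity.

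Now let $(f,a)$ be a minimizer of~\eqref{eq:1D} with $0\le f\not\equiv0$. We claim that $f^2=n_0$. If $\gamma\ge1$, the argument just given yields
\[
E_0\ge\fone[f,a]\ge E_0+\tfrac12\int h(q_0)(f^2-n_0)^2,
\]
and the claim follows. If $\gamma<1$, then $(f,a)$ defines a second reference trajectory, with a parameter $\xi_1$. Apply Proposition~\ref{pro:tail} with the larger of $\xi_0,\xi_1$ as reference. At $q=0$ the function $z$ is strictly increasing in $\xi$ and vanishes at both parameters. So $\xi_1=\xi_0$, which proves the claim.

For $\lambda>\theo$ this gives uniqueness, since $\fone[f_0,\cdot]$ is strictly convex. For $\lambda=\theo$ we have $n_0=0$, so no minimizer has $f\not\equiv0$, and $\eone=0$ by Lemma~\ref{lem:exist}. In both cases $E_0=\eone$.

If $\lambda<\theo$, let $\tau:=\theo/\lambda>1$. The parameters $(\tau\lambda,\tau\gamma)$ satisfy~\eqref{eq:regime}, and
\[
e_{\lambda,\gamma}(\psi,\A)=\tau^{-2}e_{\tau\lambda,\tau\gamma}(\sqrt\tau\,\psi,\A)+(1-\tau^{-1})|\nA\psi|^2 .
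\]
Both statements follow from the case $\lambda=\theo$, with $Q(t,n)$ replaced by $\tau^{-1}Q(t,\tau n)$.
\end{proof}

\section{Density, Degree and Energy Estimates}\label{sec:density}

Fix $\theta$ with $\lambda<\theta<\min\{1,\gamma\}$. Since $|\curl\jv+Bn|\le|\nA\psi|^2$, every pair $(\psi,\A)$ satisfies
\begin{equation}\label{eq:bulk}
e-\theta\curl\jv\ge(1-\theta)|\nA\psi|^2+(\theta-\lambda)n+\tfrac12n^2+\theta(B-1)n+\tfrac12\gamma^2(B-1)^2\ge c\,e_+,
\end{equation}
where $e_+:=|\nA\psi|^2+n+n^2+(B-1)^2$.

\begin{lem}[\textbf{Decay away from the boundary}]\label{lem:decay}\mbox{}\\
Assume~\eqref{eq:regime}. Let $(\psi,\A)$ be a minimizer in $\Omega_\eps$ with $\eps$ small, or a ground state in the half-plane, in which case we put $\eps=0$ and $d=t$. On each unit disc there is a gauge in which $(\psi,\A)$ is bounded in every $C^k$ norm, uniformly in the disc and in $\eps$. Moreover $\psi$, its covariant derivatives and the derivatives of $B$ are $\OO(e^{-cd})$, and
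\[
|B-1|\le C(e^{-cd}+\eps^2).
\]
\end{lem}

\begin{proof}
Test the first equation in~\eqref{eq:GLeq} with a cut-off of $\bar\psi$ and use $n\le\lambda$. This bounds $\nA\psi$, and hence $\nabla B$, in $L^2$ on every unit disc.

Let $D_r$ be the disc of radius $r\ge1$ around a point $x$ with $d(x)\ge r+1$. Choose a constant $B_1$ with $|B_1-1|\le r^{-2}$ and $\int_{D_r}(B_1-B)\in2\pi\Z$. There is a compactly supported $\mathbf b\in H^1(\R^2;\R^2)$ whose curl in the sample is $(B_1-B)\mathbf 1_{D_r}$; the opposite flux is placed outside the sample. In the sample and outside $D_r$ we have $\mathbf b=\nabla\varphi$, with $e^{i\varphi}$ single-valued. In the half-plane we take $e^{i\varphi}=1$ far away. We compare $(\psi,\A)$ with $(\chi e^{i\varphi}\psi,\A+\mathbf b)$, where $\chi=0$ on $D_r$ and $\chi=1$ outside $D_{r+1}$. With~\eqref{eq:bulk} this gives
\[
c\int_{D_r}e_++\theta\oint_{\dd D_r}\jv\ \le\int_{D_r}e\ \le\ C\int_{D_{r+1}\setminus D_r}\big(|\nA\psi|^2+n\big)+Cr^{-2}.
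\]
Averaging over $r\in[R,R+1]$, we find for $\mathcal M(R):=\int_{D_R}e_+$ that
\[
\mathcal M(R)\le C\int_{D_{R+2}\setminus D_R}\big(|\nA\psi|^2+n\big)+CR^{-2}.
\]
Thus $\mathcal M(R)\le CR$, and also $\mathcal M(R)\le\frac C{C+1}\mathcal M(R+2)+CR^{-2}$. Iterating,
\begin{equation}\label{eq:hole}
\mathcal M(R)\le CR^{-2}\qquad\text{if }d(x)\ge2R+4 .
\end{equation}

In particular $B$ is bounded in $L^2$ on interior unit discs. Near the boundary the same follows from the bound on $\nabla B$ and the condition $B=1$. Elliptic regularity for~\eqref{eq:GLeq} in a local Coulomb gauge now gives the $C^k$ bounds.

By~\eqref{eq:hole} there is then $R_0$ such that $B\ge\theta$ where $d\ge R_0$. For a weight $\chi$ supported in this region,
\[
\theta\int\chi^2n\le\int|\nA(\chi\psi)|^2\le\int\big(\lambda\chi^2+|\nabla\chi|^2\big)n .
\]
Take $\chi=\min\{1,(d-R_0)_+\}\,e^{-c|\cdot-x|}$ with $c$ small. This gives $\int_{D_1}n\le Ce^{-cd(x)}$, and the pointwise decay follows from~\eqref{eq:GLeq}. Finally, use~\eqref{eq:hole} with $R$ a small multiple of $\eps^{-1}$, or with $R\to\infty$ in the half-plane. It provides a point at depth at least $R$ where $|B-1|\le CR^{-2}$. Integrating $\nabla B$ from that point proves the last estimate.
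\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:sym}, item 2]
We use the gauge $\A=-a(s,t)\es$ with $a=t-\int_t^\infty(B-1)$. By Lemma~\ref{lem:decay}, $\psi$, $a-t$ and their derivatives are $\OO(e^{-ct})$, uniformly in $s$. In this gauge the 1D minimizer reads
\[
\psi^\varphi=f_0(t)e^{i(a_\infty s+\varphi)},\qquad a^0=a_0-a_\infty,\qquad\varphi\in\R .
\]

\step{Step 1. Comparison.} Let $s_2-s_1\ge4$. Let $\Delta_i$ be the distance between $(\psi,a)$ and the closest pair $(\psi^{\varphi_i},a^0)$ on $\{|s-s_i|\le1\}$, in the $C^1$ norm with weight $e^{ct/2}$. Note that $\Delta_i\le C$. On $[s_1+1,s_2-1]$ we use the trial state $(\psi^{\varphi(s)},a^0)$. Here $\varphi(s)$ is affine, joins $\varphi_1$ to $\varphi_2$ modulo $2\pi$, and has slope $\OO((s_2-s_1)^{-1})$. The term linear in the slope vanishes, because $2\int a_0f_0^2=m_0(0)=0$. We interpolate linearly with $(\psi,a)$ in the two remaining unit strips, and also at a height that we send to infinity. Minimality gives
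\begin{equation}\label{eq:compare}
\int_{s_1}^{s_2}\!\!\int_0^\infty e\le(s_2-s_1)\eone+C(\Delta_1+\Delta_2)+\frac C{s_2-s_1}.
\end{equation}
Together with~\eqref{eq:lower}, this shows that $\mathcal N$ is integrable on $\R^2_+$.

\step{Step 2. Solutions with $\mathcal N\equiv0$.} Consider a solution of~\eqref{eq:GLeq} with the above bounds, which has $\mathcal N\equiv0$ and energy at most $(s_2-s_1)\eone+C$ on every half-strip. Then $n$, $B$ and $a$ depend only on $t$. By~\eqref{eq:GLeq}, $j_t=0$ and $j_s$ depends only on $t$. If $\psi\not\equiv0$, it follows that $\psi=f(t)e^{i(\tau s+\varphi)}$, with $f$ real and $\tau,\varphi$ constant, on a horizontal strip where $n>0$. The function $(\dd_s-i\tau)\psi$ solves the same linear elliptic equation as $\psi$ and vanishes on this strip. By unique continuation the representation holds everywhere. The energy bound forces $(|f|,a+\tau)$ to minimize~\eqref{eq:1D}, and the same is true with $f=0$ if $\psi\equiv0$. By item~1, the solution is one of the pairs $(\psi^\varphi,a^0)$.

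\step{Step 3. Conclusion.} Along some sequences $s_1\to-\infty$ and $s_2\to+\infty$, the translates of $(\psi,a)$ converge in the weighted norm on bounded $s$-intervals. Step~2 applies to the limits, since $\mathcal N$ is integrable. Hence $\Delta_1,\Delta_2\to0$, and the lateral terms in~\eqref{eq:lower} tend to zero. Now~\eqref{eq:lower} and~\eqref{eq:compare} give $\mathcal N\equiv0$, and Step~2 applies to $(\psi,a)$ itself.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:large}]
Near $\dd\Omega_\eps$ we use the counterclockwise arclength $s$ and the distance $t=d$ as coordinates. The metric is $J^2\diff s^2+\diff t^2$, where $J=1-\eps kt$ and $k=k(\eps s)$ is the curvature of $\dd\Omega$.

\step{Step 1. Density and degree.} Center the coordinates at arbitrary points of $\dd\Omega_\eps$. By Lemma~\ref{lem:decay}, after gauge transformations a subsequence of the minimizers converges in $C^2_{\rm loc}(\overline{\R^2_+})$. The limit is a ground state, because any perturbation of bounded support can be added to $(\psi_\eps,\A_\eps)$ and the energy differences converge. By Theorem~\ref{teo:sym}, the gauge invariant quantities $n$, $B$, $\jv$ and $|(\nA)_s\psi|$, $|(\nA)_t\psi|$ converge to those of the 1D minimizer, uniformly in $s$ and locally uniformly in $t$. With Lemma~\ref{lem:decay} this proves~\eqref{eq:uniform}. If $\lambda>\theo$, then $f_0(0)>0$ and
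\[
2\pi\deg(\psi_\eps,\dd\Omega_\eps)=\oint_{\dd\Omega_\eps}\frac{j_s}n+\int_{\Omega_\eps}B=\frac{|\Omega|}{\eps^2}+\frac{|\dd\Omega|}\eps\Big(a_0(0)+\int_0^\infty(a_0'-1)+o(1)\Big),
\]
which is~\eqref{eq:degree}.

\step{Step 2. Lower bound.} Let $R=|\log\eps|^2$. By Lemma~\ref{lem:decay}, the region $d\ge R$ contributes $o(1)$ to the energy. In the layer $t\le R$ we regard $\A$ as a one-form in $(s,t)$, with curl $\tilde B=JB$, and let $e_{\rm flat}$ be~\eqref{eq:e} computed in these coordinates. Expanding in $\eps kt$,
\begin{equation}\label{eq:expand}
Je=e_{\rm flat}+\eps kt\Big[|(\nA)_s\psi|^2-|(\nA)_t\psi|^2+\lambda n-\tfrac12n^2+\tfrac12\gamma^2(\tilde B^2-1)\Big]+\OO(\eps^2t^2).
\end{equation}
The bracket is $\OO(e^{-ct}+\eps(1+t))$. By Step~1 and the constraint in~\eqref{eq:sys}, it converges to $-2(f_0'^2-a_0^2f_0^2)$. Since $\int\eps k\,\diff s=2\pi$, the last two terms of~\eqref{eq:expand} integrate to $-2\pi E_{\rm corr}+o(1)$. For the first term we cut off $\psi$ and $\tilde B-1$ near $t=R$, at a cost $o(1)$, and apply~\eqref{eq:lower} on one period. The lateral terms cancel, so $\iint e_{\rm flat}\ge\eps^{-1}|\dd\Omega|\eone-o(1)$.

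\step{Step 3. Upper bound.} Take $\A\in H^1$ with $B=a_0'(t)/J$ for $t\le R$ and $B=1$ elsewhere. In the layer the form $\A+a_0\,\diff s$ is closed. So it equals $\diff\varphi-\tau\,\diff s$, with $e^{i\varphi}$ single-valued and a constant $\tau=\OO(\eps)$. Let $\psi=f_0(t)e^{i\varphi}$, cut off near $t=R$. Since $\int a_0f_0^2=0$, we have $\iint e_{\rm flat}=\eps^{-1}|\dd\Omega|\eone+\OO(\eps)$. The other terms of~\eqref{eq:expand} have the same limit as before. This proves~\eqref{eq:energy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:phase}]
The first condition means $\lambda<\min\{\theo,\gamma\}$. By~\eqref{eq:uniform}, $\psi_\eps\to0$ and $B\to1$ uniformly. Suppose that $\psi_\eps\not\equiv0$ along a sequence. Around a maximum point, and after gauge transformations, a subsequence of $\psi_\eps/\|\psi_\eps\|_\infty$ converges to a bounded solution $\psi\not\equiv0$ of $-\nA^2\psi=\lambda\psi$. Here $B=1$, and the domain is the plane or the Neumann half-plane. With $\chi=e^{-c|x|}$,
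\[
\theo\int\chi^2|\psi|^2\le\int|\nA(\chi\psi)|^2=(\lambda+c^2)\int\chi^2|\psi|^2 ,
\]
which is false for small $c$.

The second condition means $\lambda>\min\{\theo,\gamma\}$, and we must show that $E_\eps<0$. If $\lambda>\gamma$, the pair $(\sqrt\lambda,0)$ has $e=\frac12(\gamma^2-\lambda^2)<0$. Otherwise $\theo<\lambda\le\gamma$. Since $E_\eps$ is non-increasing in $\lambda$, it suffices to apply~\eqref{eq:energy} with a parameter in $(\theo,\min\{1,\lambda\})$.
\end{proof}

\appendix

\section{Basic Facts on the 1D Problem}\label{sec:app}

Let $w\sim t^{(\lambda-1)/2}e^{-t^2/2}$ be the decaying solution of Weber's equation $w''=(t^2-\lambda)w$. It is positive because $\lambda<1$.

\begin{lem}[\textbf{Decaying trajectories}]\label{lem:tail}\mbox{}\\
For $\xi\ge0$ there is a trajectory $X_\xi$, defined for large $t$ and smooth in $\xi$, with $n=\xi w^2r^2$, $r\to1$ and $a-t\to0$. Every solution of the differential equations in~\eqref{eq:EL} with $f>0$, $f\to0$ and $a'\to1$ is a translate of some $X_\xi$ with $\xi>0$. The $\xi$-derivatives of $r,q,y,a$ are $\OO(e^{-t^2/2})$, locally uniformly in $\xi$, and
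\[
\alpha\sim2t,\qquad\beta\sim\frac{1-\lambda}{2t},\qquad\sigma\sim\frac{1-\lambda}t,\qquad1-q\sim\frac{1-\lambda}{2t^2},\qquad q'\sim\frac{1-\lambda}{t^3}.
\]
If $X_\xi$ is admissible on $[t,\infty)$ and $t\ge0$, then $\xi\le n(t)/w(t)^2$.
\end{lem}

\begin{proof}
For $f=\sqrt\xi\,wr$, the differential equations and the conditions at infinity are equivalent to
\begin{equation}\label{eq:fixed}
\begin{gathered}
a(t)=t+\frac1{\gamma^2}\int_t^\infty m,\qquad m(t)=2\int_t^\infty an,\\
r(t)=1+\int_t^\infty\frac{\diff\tau}{w(\tau)^2}\int_\tau^\infty\diff x\,w^2\,(a^2-x^2+n)\,r .
\end{gathered}
\end{equation}
For bounded $\xi$ and large $t_0$, this is a contraction for $(r-1,a-t)$ in a small ball of $L^\infty(t_0,\infty)^2$, and it depends smoothly on $\xi$. We set $y=(wr)'/(wr)$ and $q=2(wr)^{-2}\int_t^\infty a(wr)^2$. The constraint holds because $(wr)^2(y^2-a^2-U)$ is constant and tends to zero.

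By~\eqref{eq:fixed}, the functions $r,q,y,a$ differ from their values at $\xi=0$ by $\OO(e^{-t^2/2})$, and their $\xi$-derivatives obey the same bound. At $\xi=0$ we have $a=t$, $\beta=-t-w'/w$ and $1-q=-\beta'$. The asymptotics thus follow from the classical expansion $w'/w=-t-(1-\lambda)/(2t)+\OO(t^{-3})$, which may be differentiated.

If $f>0$, $f\to0$ and $a'\to1$, then $f$ has Gaussian decay, and so does $a-t$ after a translation. Hence $f/w$ has a positive limit and~\eqref{eq:fixed} holds. In the situation of the last assertion, \eqref{eq:fixed} gives $a(x)\ge x\ge0$ on $[t,\infty)$, and hence $r\ge1$.
\end{proof}

\begin{lem}[\textbf{Minimizers and reference trajectories}]\label{lem:exist}\mbox{}\\
Assume~\eqref{eq:regime}. If $\lambda>\theo$, then $\eone<0$. If $\eone<0$, it is attained. Every minimizer with $0\le f\not\equiv0$ defines a reference trajectory and satisfies~\eqref{eq:E0}. If $\lambda=\theo$, a translate of $X_0$ is a reference trajectory.
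\end{lem}

\begin{proof}
For $\lambda>\theo$, a small multiple of the minimizer of~\eqref{eq:theta}, with $a=t-\sqrt{\theo}$, has negative energy.

Add $\theta(\min\{t,1\}\,af^2)'$ to the integrand of~\eqref{eq:1D}, which does not change the integral. The new integrand is convex in $(f',a')$. By~\eqref{eq:bulk}, it is at least $c\,e_+-Cf^2\mathbf 1_{[0,1]}$. So $\int e_+$ is bounded along a minimizing sequence. If $\eone<0$, then $\int_0^1f^2$ stays away from zero, and therefore $a$ is locally bounded. Lower semicontinuity gives a minimizer.

A minimizer with $0\le f\not\equiv0$ solves~\eqref{eq:EL}, and $0<f^2<\lambda$ by the strong maximum principle. Since $m\in L^2$ and $m'=-2af^2\in L^1$, we have $B\to1$. So it is a translate of some $X_\xi$. The equation $B''-2yB'=2nB/\gamma^2$ and $B(0)=1$ give $0<B\le1$. Hence $q\ge0$ and $a(0)\le0$, while the constraint gives $a(0)^2=\lambda-n(0)/2>0$. Integrating by parts, $2\int a^2n=-\int am'=\int Bm$. Therefore
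\[
\fone[f,a]=\int\big(f'^2-a^2n+V\big)=2\int V .
\]

For $\lambda=\theo$, let $f$ be the positive minimizer of~\eqref{eq:theta}. Take $n=0$, $y=f'/f$, $a=t-\sqrt{\theo}$ and $q=\lambda+y^2-a^2$. This is a translate of $X_0$ with $q(0)=y(0)=0$. The function $qf^2$ vanishes at $0$ and at infinity and has the derivative $-2af^2$. So it is non-negative.
\end{proof}

\end{document}
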